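\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{pr}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{co}[theorem]{Corollary}
\newtheorem{prob}[theorem]{Problem}
\theoremstyle{definition}
\newtheorem{de}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\rows}{\textstyle\bigwedge}

\title{The Pole Placement Problem over the Real Numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  Let $A,B,C$ be real matrices of sizes $n\times n$, $n\times m$ and
  $p\times n$. The pole placement problem is to find a real matrix $K$
  for which $A+BKC$ has a prescribed characteristic polynomial.

  We determine all $m,p,n$ for which a generic triple $(A,B,C)$ admits
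  every real monic polynomial of degree $n$. This happens if and only
  if $n<mp$, or $n=mp$ and the Grassmannian of $p$-planes in
  $(m+p)$-space has odd degree. In particular it never happens when
  $n=mp$ and $m,p\geq 3$. This proves a conjecture of Rosenthal and
  Sottile.\bigskip

\noindent
{\bf Keywords:} Inverse eigenvalue problems, static output feedback,
real Schubert calculus.
\end{abstract}

\section{Introduction}

Over an algebraically closed field, the generic solvability of an
inverse eigenvalue problem is largely a matter of counting parameters.
Rosenthal and Wang~\cite{rw01}, extending work of
Friedland~\cite{fr77}, proved a general theorem of this kind. Let
$\cZ$ be a variety of $n\times n$ matrices and let $M$ be a generic
matrix. Then the products $MZ$, $Z\in\cZ$, realize a generic
characteristic polynomial exactly when $\dim\cZ\geq n$ and the
determinant is not constant on $\cZ$. They point out that their method
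does not apply to other fields.

The methods of~\cite{rw01} come in part from control theory, where the
field that matters is $\R$. There the basic question is the following.

\begin{prob}\label{problem}
  Let $A,B,C$ be real matrices of sizes $n\times n$, $n\times m$ and
  $p\times n$, and let $\varphi(s)$ be a real monic polynomial of
  degree $n$. Is there a real $m\times p$ matrix $K$ with
  $$
  \det(sI-A-BKC)=\varphi(s)\,?
  $$
\end{prob}

Here $A+BKC$ governs the system $\dot x=Ax+Bu$, $y=Cx$ under the
static output feedback $u=Ky$. We call Problem~\ref{problem}
{\em generically solvable} if, for all $(A,B,C)$ in a nonempty Zariski
open set, it has a solution for every $\varphi$.

The condition $n\leq mp$ is necessary. Brockett and Byrnes~\cite{bb81}
showed that it is sufficient over $\C$, and that for $n=mp$ the number
of complex solutions is the degree of a Grassmannian,
$$
d(m,p)=\frac{1!\,2!\cdots(p-1)!\,(mp)!}{m!\,(m+1)!\cdots(m+p-1)!}.
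$$
When this number is odd, one of the solutions is real.
Wang~\cite{wa92} proved that $n<mp$ is always sufficient over $\R$;
see also~\cite{rsw95}. What remains is the case where $n=mp$ and
$d(m,p)$ is even, which includes all pairs with $m,p\geq3$.

Willems and Hesselink~\cite{wh78} found that generic solvability fails
for $(m,p,n)=(2,2,4)$. Rosenthal and Sottile~\cite{rs98} showed by a
computer calculation that it fails for $(4,2,8)$, and they conjectured
that it fails whenever $n=mp$ and $d(m,p)$ is even. Eremenko and
Gabrielov proved this when $m$ and $p$ are both
even~\cite{eg02a,eg02b}. As far as we know, no case with $m$ or $p$
odd has been settled in the literature, not even $(3,3,9)$. The
examples of Eremenko and Gabrielov come from the Wronski map. For odd
$m+p$ that map has nonzero real degree~\cite{eg02c}, so that neither
it nor any nearby map can furnish an example.

In this paper we prove the conjecture, and so complete the list of
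triples $(m,p,n)$ for which Problem~\ref{problem} is generically
solvable (Theorem~\ref{main}). The main part is a single construction
which covers all $m,p\geq3$. We join a complex system of half the
required degree to its conjugate, and we prescribe poles on widely
separated scales. A real solution would then degenerate into a chain
of graded subspaces. We attach an angle to each graded subspace, and
show that this angle increases along the chain by a small positive
amount, although it vanishes at both ends. The case $\min(m,p)=2$
needs a separate and shorter argument.

Two ingredients have well known precedents. Separation of scales was
used by Sottile~\cite{so99} and by Eremenko and
Gabrielov~\cite{eg02c} to make all solutions of a Schubert problem
real. The use of polynomials with complex coefficients, and the
doubling step for $\min(m,p)=2$, are in the spirit of the
constructions of nonsingular bilinear maps by Milgram~\cite{mi67} and
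Lam~\cite{la68}.

\section{Preliminaries}

We first record the known results on which the classification relies.

\begin{pr}\label{known}
  \begin{enumerate}
  \item[(a)] {\rm (Wang~\cite{wa92})} If $n<mp$, then
    Problem~\ref{problem} is generically solvable.
  \item[(b)] {\rm (Brockett and Byrnes~\cite{bb81})} The same holds if
    $n=mp$ and $d(m,p)$ is odd.
  \item[(c)] {\rm (Berstein~\cite{be76})} The number $d(m,p)$ is odd
    if and only if $\min(m,p)=1$, or $\min(m,p)=2$ and $\max(m,p)+1$
    is a power of two.
  \end{enumerate}
\end{pr}

We also use a standard fact of realization theory~\cite{ka80}. Every
real rational matrix $G(s)$ which vanishes at infinity can be written
as $C(sI-A)^{-1}B$ with real $A,B,C$, in such a way that $\det(sI-A)$
is the monic least common denominator of all minors of $G$.

\begin{de}
  The pair $(m,p)$ is {\em obstructed} if, for $n=mp$, there is a
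  nonempty Euclidean open set of data $(A,B,C,\varphi)$ for which
  Problem~\ref{problem} has no solution.
\end{de}

Transposition shows that $(m,p)$ is obstructed if and only if $(p,m)$
is.

Next we pass to the Grassmannian, as in~\cite{bb81,rs98}. Let $V$ be a
real Euclidean space of dimension $N=m+p$. A {\em plane} will always
be a real $p$-dimensional subspace of $V$. The exterior product of a
basis of a plane is a {\em Pl\"ucker vector}. Pl\"ucker vectors are
thus real and nonzero, and those of length one form a compact set.

A {\em decomposable form} is an expression
$\ell_1\wedge\dots\wedge\ell_p$, where the $\ell_r:V\to\C$ are
$\R$-linear. It is the linear function on $\bigwedge^pV$ which takes
the value $\det(\ell_r(v_l))$ at $v_1\wedge\dots\wedge v_p$. The
decomposable forms, zero included, make up a closed set. Given real
coordinates $x_1,\dots,x_N$ on $V$ and a $p\times m$ matrix $G$, we
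write $\rows[I\ \ G]$ for the exterior product of the rows of
$[I\ \ G]$. Up to sign its coefficients are the minors of $G$, the
empty minor being~$1$.

\begin{lem}\label{real}
  Let $\beta(s)$ be a real polynomial of degree at most $n=mp$ whose
  values are decomposable forms, and let $\varphi\neq0$ be a real
  polynomial of degree at most $n$. Suppose that
  $\beta(s)(w)\notin\R\varphi$ for every Pl\"ucker vector $w$. Then
  $(m,p)$ is obstructed.
\end{lem}

\begin{proof}
  Choose $s_0\in\R$ with $\beta(s_0)\neq0$ and $\varphi(s_0)\neq0$,
  and apply the substitution $h(s)\mapsto s^nh(s_0+1/s)$ to $\beta$
  and $\varphi$. After this we may assume that $\varphi$ is monic of
  degree $n$ and that, in suitable real coordinates, the coefficient
  of $s^n$ in $\beta$ is $x_1\wedge\dots\wedge x_p$. Then
  $$
  \beta(s)=\psi(s)\,\rows[I\ \ G(s)],
  $$
  where $\psi$ is monic of degree $n$, and $G$ is a real rational
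  matrix vanishing at infinity. The polynomial $\psi$ is a common
  denominator of the minors of $G$. Take a realization of $G$ as
  above. By adding a diagonal block to $A$, zero rows to $B$ and zero
  columns to $C$, we achieve $\det(sI-A)=\psi(s)$.

  Let $\left[\begin{smallmatrix}K_1\\K_2\end{smallmatrix}\right]$ be
  an $N\times p$ matrix with orthonormal columns, where $K_1$ is
  square, and let $w$ be the exterior product of its columns. The
  polynomial
  \begin{equation}\label{closed}
  \det\begin{bmatrix}sI-A&-BK_2\\ C&K_1\end{bmatrix}
  =\det(sI-A)\det\bigl(K_1+C(sI-A)^{-1}BK_2\bigr)
  \end{equation}
  equals $\beta(s)(w)$, so it and $\varphi$ are linearly independent.
  By compactness, (\ref{closed}) and $\varphi$ stay linearly
  independent for all such $K_1,K_2$ when $(A,B,C,\varphi)$ varies in
  a small neighborhood. For real $K$, the polynomial $\det(sI-A-BKC)$
  is a nonzero multiple of~(\ref{closed}), formed with an orthonormal
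  basis of the column space of
  $\left[\begin{smallmatrix}I\\-K\end{smallmatrix}\right]$. It
  therefore differs from $\varphi$.
\end{proof}

\section{New Results}

Our main result is the following.

\begin{theorem}\label{main}
  Problem~\ref{problem} is generically solvable if and only if one of
  the following holds:
  \begin{enumerate}
  \item[(i)] $n<mp$;
  \item[(ii)] $n=mp$ and $\min(m,p)=1$;
  \item[(iii)] $n=mp$, $\min(m,p)=2$ and $\max(m,p)+1$ is a power of
    two.
  \end{enumerate}
  In all other cases there is a nonempty Euclidean open set of data
  $(A,B,C,\varphi)$ for which it has no solution.
\end{theorem}

It will be deduced from two statements about the critical dimension.

\begin{theorem}\label{three}
  Every pair $(m,p)$ with $m,p\geq3$ is obstructed.
\end{theorem}

\begin{pr}\label{two}
  If $m+1$ is not a power of two, then $(m,2)$ is obstructed.
\end{pr}

\begin{proof}[Proof of Theorem~\ref{main}]
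  Each of (i)--(iii) is sufficient by Proposition~\ref{known}. If
  $n>mp$, the solvable data form the image of a polynomial map from a
  space of smaller dimension, and so lie in a proper algebraic subset.
  Up to transposition, the remaining cases are those of
  Theorem~\ref{three} and Proposition~\ref{two}.
\end{proof}

\subsection*{Joining a complex system to its conjugate}

The first step toward Theorem~\ref{three} replaces the real curve of
Lemma~\ref{real} by a complex curve of half the degree.

\begin{lem}\label{glue}
  Write $mp=2\delta+\kappa$ with $\kappa\in\{0,1\}$, and assume
  $\delta\geq1$. Let $\alpha(t)$ be a complex polynomial of degree at
  most $\delta$ whose values are decomposable forms, and let $f\neq0$
  be a complex polynomial of degree at most $\delta$. Suppose that
  \begin{enumerate}
  \item[(a)] in suitable real coordinates, $\alpha(0)$ is a nonzero
    multiple of
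    $x_1\wedge\dots\wedge x_{p-1}\wedge(x_p+i\kappa x_{p+1})$;
  \item[(b)] $\alpha(t)(w)\notin\C f$ for every Pl\"ucker vector $w$.
  \end{enumerate}
  Then $(m,p)$ is obstructed.
\end{lem}

\begin{proof}
  By compactness, (b) survives a small change of $f$. We may thus
  assume that $f$ has $\delta$ distinct nonzero roots
  $t_1,\dots,t_\delta$. Now (b) says that no Pl\"ucker vector is a
  common zero of $\alpha(t_1),\dots,\alpha(t_\delta)$. By (a), after
  multiplying $\alpha$ by a constant,
  $$
  \alpha(t)=\psi(t)\,\rows[I\ \ iE+H(t)],\qquad \psi(0)=1,\quad H(0)=0,
  $$
  where $E$ is a real matrix of rank $\kappa$ and $H$ is rational.
  The minors of $H$ are constant linear combinations of the minors of
  $iE+H$. Hence their products with $\psi$ are polynomials of degree
  at most $\delta$.

  Let $\bar\psi$ and $\bar H$ be obtained by conjugating the
  coefficients, and put
  $$
  \gamma(s,t,u)=\psi(t)\bar\psi(u)\,\rows[I\ \ sE+H(t)+\bar H(u)].
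  $$
  A minor of a sum of three matrices is a signed sum of products of
  three minors, one from each summand. So $\gamma$ is a polynomial of
  degree at most $\kappa$ in $s$, and at most $\delta$ in each of $t$
  and $u$. Moreover $\gamma(i,t,0)=\alpha(t)$. For $\varepsilon>0$ it
  follows that
  $$
  \beta(s)=(s^2+1)^\delta\,
  \gamma\Bigl(s,\frac{\varepsilon}{s-i},\frac{\varepsilon}{s+i}\Bigr)
  $$
  is a real polynomial of degree at most $2\delta+\kappa=mp$ with
  decomposable values.

  Put $s_k=i+\varepsilon/t_k$. As $\varepsilon\to0$, the form
  $(s_k^2+1)^{-\delta}\beta(s_k)$ tends to
  $\gamma(i,t_k,0)=\alpha(t_k)$. By compactness, for small
  $\varepsilon$ no Pl\"ucker vector is a common zero of
  $\beta(s_1),\dots,\beta(s_\delta)$. Lemma~\ref{real} applies with
  $\varphi(s)=\prod_k(s-s_k)(s-\bar s_k)$.
\end{proof}

\subsection*{The construction for $m,p\geq3$}

Until the end of the proof of Theorem~\ref{three} we assume that
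$m,p\geq3$. Interchanging $m$ and $p$ if necessary, we also assume
that $p$ is even unless both are odd. Put
$$
q=\lfloor p/2\rfloor,\qquad J=\lfloor (N-1)/2\rfloor,\qquad
\delta=\lfloor mp/2\rfloor,\qquad \nu=\lfloor\delta/2\rfloor .
$$
We take for $V$ the real vector space
$$
V=V_0\oplus\dots\oplus V_J,
$$
where each $V_j$ is a copy of $\C$, except that $V_J=\R\subset\C$ when
$N$ is odd. The elements of $V_j$ are called homogeneous of degree
$j$.

A plane $X$ is {\em graded} if it is a direct sum of real subspaces
$X_j\subset V_j$. Its {\em type} is the vector $(k_0,\dots,k_J)$, where
$k_j=\dim X_j\in\{0,1,2\}$. Its {\em level} is $\sum_j jk_j-L$, where
$L=\sum_{l=0}^{p-1}\lfloor l/2\rfloor$ is the least possible value of
$\sum_j jk_j$. The largest level is
$$
\sum_{l=m}^{m+p-1}\lfloor l/2\rfloor-L=\delta .
$$
Accordingly each $w\in\bigwedge^pV$ has a decomposition
$w=w_0+\dots+w_\delta$ into components of levels $0,\dots,\delta$.

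Split $\{0,\dots,J\}$ into its two parity classes $P$ and $Q$, where
$P$ is the class of $J-1$ if $p$ is even, and the class of $q+1$ if
$p$ is odd. For a graded plane write $X_P=\bigoplus_{j\in P}X_j$. The
next lemma is the reason for the hypothesis $m,p\geq3$.

\begin{lem}\label{ends}
  Let $X$ and $Y$ be graded planes of levels $0$ and $2\nu$. Then none
  of the spaces $X_j$, $Y_j$ with $j\in P$ has dimension one, and
  $X_P\neq Y_P$.
\end{lem}

\begin{proof}
  The type of $X$ is $(2,\dots,2,0,\dots,0)$ if $p$ is even. If $p$ is
  odd it is $(2,\dots,2,1,0,\dots,0)$, with the $1$ in position
  $q\notin P$. In both cases there is a $2$ in a position of $P$, and
  a $0$ in a later position of $P$. For even $p$ this holds because
  $q\geq2$ and $J-1\geq q$. For odd $p$ one can take the positions
  $q-1$ and $q+1$.

  There is only one type of level $\delta$, and the types of level
  $\delta-1$ arise from it by moving one unit one place to the left.
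  This leaves the following possibilities for $Y$.

  If $m$ and $p$ are even, then $\delta$ is even and the type is
  $(0,\dots,0,2,\dots,2)$.

  If $m=2r+1$ and $p=2q+1$, then $\delta\equiv q+r\pmod 2$. For even
  $\delta$ the type is $(0,\dots,0,1,2,\dots,2)$, with the $1$ in
  position $r$. For odd $\delta$ it is
  $$
  (0,\dots,0,1,0,2,\dots,2)\quad\mbox{or}\quad
  (0,\dots,0,2,1,2,\dots,2),
  $$
  with the $1$ in position $r-1$ or $r+1$. So the position of the $1$
  always has the parity of $q$.

  If $m$ is odd and $p=2q$, then $\delta\equiv q\pmod2$. For even $q$
  the type is $(0,\dots,0,1,2,\dots,2,1)$, with ones in positions
  $J-q$ and $J$. For odd $q$ we have $q\geq3$, and the type is
  $$
  (0,\dots,0,1,0,2,\dots,2,1)\quad\mbox{or}\quad
  (0,\dots,0,2,1,2,\dots,2,1),
  $$
  with ones in positions $J-q\mp1$ and $J$. So the positions of the
  ones always have the parity of $J$.

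  None of these types has a $1$ in a position of $P$. None has a $0$
  to the right of a $2$, and therefore $Y_P\neq X_P$.
\end{proof}

Define a total order $\prec$ on $\{0,\dots,J\}$ by listing {\em first
$P$ in decreasing order, and then $Q$ in increasing order}. For
example,
$$
\cdots\prec4\prec2\prec0\prec1\prec3\prec5\prec\cdots
$$
if $P$ is the class of even numbers.

All angles will be taken in $\T=\R/\frac{\pi}{2}\mathbb{Z}$, so that
multiplication by $i$ or by a nonzero real number does not change the
argument of a complex number. Let $X$ be a graded plane of type
$(k_j)$. Define $\theta_j(X)\in\T$ by $X_j=\R e^{i\theta_j(X)}$ if
$k_j=1$, and put $\theta_j(X)=0$ otherwise. For a set $I$ of indices
let
\begin{equation}\label{theta}
  \Theta_I(X)=\sum_{j\in I}(-1)^{c_j}\,\theta_j(X),\qquad
  c_j=\sum_{l\in I,\ l\prec j}k_l .
\end{equation}
We write $\Theta$ for $\Theta_{\{0,\dots,J\}}$. Since $P$ precedes
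$Q$,
\begin{equation}\label{split}
  \Theta(X)=\Theta_P(X)+(-1)^{\dim X_P}\,\Theta_Q(X).
\end{equation}
Finally we fix the small number
$$
\eta=\frac1{4J\delta}.
$$

\begin{lem}\label{form}
  There is a decomposable form $\alpha$ with the following property.
  If $X$ is a graded plane of type $(k_j)$ with Pl\"ucker vector $w$,
  then $\alpha(w)\neq0$, and the distance in $\T$ between
  $$
  \arg\alpha(w)\qquad\mbox{and}\qquad \Theta(X)-\eta\sum_j j^2k_j
  $$
  is less than $\eta/8$.
\end{lem}

\begin{proof}
  Let $\pi_j\in\{1,\dots,J+1\}$ be the place of $j$ in the order
  $\prec$, and let $\sigma$ denote complex conjugation. For a large
  real number $\tau$ put $\alpha=\ell_1\wedge\dots\wedge\ell_p$, where
  $$
  \ell_r(v_0,\dots,v_J)=\sum_{j=0}^J
  \tau^{r\pi_j}\,e^{-i\eta j^2}\,\sigma^{r-1}(v_j).
  $$
  Choose a basis of $X$ consisting of a unit vector in each
  one-dimensional $X_j$ and of the vectors $1,i$ in each
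  two-dimensional $X_j$. Sort it by degree according to $\prec$. We
  may assume that $w$ is the exterior product of this basis.

  Each term of the determinant $\alpha(w)$ is an integer power of
  $\tau$ times a number of modulus one, and it contains the factor
  $\exp(-i\eta\sum j^2k_j)$. By the rearrangement inequality, the
  power of $\tau$ is maximal exactly for the permutations which
  preserve the degrees of the basis vectors. Apart from these common
  factors, the sum of the maximal terms is a product of determinants
  of diagonal blocks. A two-dimensional $X_j$ contributes $\pm2i$. A
  one-dimensional $X_j$, spanned by the unit vector $v$, contributes
  $\sigma^{c}(v)$ with $c=\sum_{l\prec j}k_l$. The product has modulus
  at least one and argument $\Theta(X)$. On the same scale the other
  terms add up to at most $p!/\tau$ in modulus. This bound does not
  depend on $X$, so every sufficiently large $\tau$ will do.
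\end{proof}

Fix such a form $\alpha$. For real $t\neq0$ let $D(t)$ be the operator
which multiplies $V_j$ by $t^j$. The forms $t^{-L}\alpha\circ D(t)$
are the values of a polynomial $\alpha(t)$ of degree at most $\delta$,
namely
$$
\alpha(t)(w)=F_w(t):=\sum_{k=0}^{\delta}\alpha(w_k)\,t^k .
$$
For complex $t\neq0$ the form $t^L\alpha(t)$ arises by multiplying the
$j$th summand of each $\ell_r$ by $t^j$. So all values of $\alpha(t)$
are decomposable.

Let $W$ be an arbitrary plane, with Pl\"ucker vector $w$. Any two
flags in a vector space have a common adapted basis. Thus $W$ has a
basis such that each of the spaces $W\cap\bigoplus_{l\geq j}V_l$ and
$W\cap\bigoplus_{l\leq j}V_l$ is spanned by a subset of it. We call
such a basis {\em adapted}. The lowest nonzero homogeneous components
of its vectors are linearly independent, and so are the highest ones.
Hence the first and the last nonzero components of $w$ are Pl\"ucker
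vectors of graded planes. We denote these planes by $W^-$ and $W^+$.
By Lemma~\ref{form},
\begin{equation}\label{order}
  F_w\neq0,\qquad \operatorname{ord}_{t=0}F_w=\operatorname{level}W^-,
  \qquad \deg F_w=\operatorname{level}W^+ .
\end{equation}

The next lemma is the central step. It shows that $\Theta_P$ can move
in one direction only.

\begin{lem}\label{step}
  Suppose that $F_w$ is a constant multiple of $t^k(1+t^2)$. Then
  either $W^+_P=W^-_P$, or $\Theta_P(W^+)-\Theta_P(W^-)$ is
  represented by a real number in the interval $[\eta,4J\eta]$.
\end{lem}

\begin{proof}
  Put $\Delta=\Theta_P(W^+)-\Theta_P(W^-)$. By~(\ref{order}) we have
  $w=w_k+w_{k+1}+w_{k+2}$, and
  \begin{equation}\label{block}
    \alpha(w_k)=\alpha(w_{k+2}),\qquad \alpha(w_{k+1})=0 .
  \end{equation}
  For each vector of an adapted basis take the difference between its
  highest and its lowest degree. These differences add up to $2$. Let
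  $S$ be the graded subspace spanned by the homogeneous vectors of the
  basis. There are then either one or two further basis vectors.

  Suppose first that there is one, with lowest degree $a$ and highest
  degree $a+2$. Then $W^-$ and $W^+$ differ only in the degrees $a$
  and $a+2$. If $a\in Q$, then $W^+_P=W^-_P$. If $a\in P$, then
  $\Delta=\Theta(W^+)-\Theta(W^-)$ by~(\ref{split}). By~(\ref{block})
  and Lemma~\ref{form}, this is within $\eta/4$ of
  $((a+2)^2-a^2)\eta=(4a+4)\eta$. As $a+2\leq J$, the assertion
  follows.

  Now suppose that there are two further basis vectors. They have the
  form $u^0+u^1$ and $v^0+v^1$, where
  $$
  u^0\in V_a,\quad u^1\in V_{a+1},\quad
  v^0\in V_b,\quad v^1\in V_{b+1},\qquad a\leq b<J.
  $$
  For $\lambda,\mu\in\{0,1\}$ put
  $X^{\lambda\mu}=S+\R u^\lambda+\R v^\mu$, so that $X^{00}=W^-$ and
  $X^{11}=W^+$. We abbreviate $\Theta_I(X^{\lambda\mu})$ to
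  $\Theta_I^{\lambda\mu}$. The first equation in~(\ref{block}) and
  Lemma~\ref{form} give
  \begin{equation}\label{outer}
    \Theta^{11}-\Theta^{00}=(2a+2b+2)\eta+\epsilon_1,\qquad
    |\epsilon_1|<\eta/4 .
  \end{equation}

  If $a=b$, then $S_a=S_{a+1}=0$. The passage from $W^-$ to $W^+$
  replaces the two-dimensional component $V_a$ by $V_{a+1}$, and so
  $\Theta^{11}=\Theta^{00}$. This contradicts~(\ref{outer}), because
  \begin{equation}\label{small}
    2\eta\leq(4a+2)\eta<4J\eta\leq 1/4 .
  \end{equation}

  Hence $a<b$. Let $y$ be the exterior product of a basis of $S$. Up
  to a nonzero factor,
  $$
  w_{k+1}=y\wedge u^1\wedge v^0+y\wedge u^0\wedge v^1 .
  $$
  The vectors $u^0$ and $v^1$ lie outside $S$ and have different
  degrees, so the second summand is a Pl\"ucker vector of a graded
  plane. Thus $\alpha$ does not vanish on it. By~(\ref{block}),
  $\alpha$ takes the opposite value on the first summand. It follows
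  that $X^{10}$ and $X^{01}$ are both graded planes, and
  Lemma~\ref{form} gives
  \begin{equation}\label{inner}
    \Theta^{01}-\Theta^{10}=(2b-2a)\eta+\epsilon_2,\qquad
    |\epsilon_2|<\eta/4 .
  \end{equation}
  We distinguish three cases.\smallskip

  {\em Case 1: $b\geq a+2$.} Consider the terms of the
  sum~(\ref{theta}) for $\Theta^{\lambda\mu}$. In the order $\prec$,
  an index $j\geq b$ is preceded by both or by neither of $a$ and
  $a+1$. So its term does not depend on $\lambda$. An index $j<b$ is
  preceded by exactly one of $b$ and $b+1$, namely the one in $P$. So
  its term changes sign when $\mu$ is changed. Consequently
  $$
  \Theta^{00}+\Theta^{01}=\Theta^{10}+\Theta^{11}.
  $$
  The left sides of (\ref{outer}) and (\ref{inner}) are therefore
  equal, and $(4a+2)\eta$ is within $\eta/2$ of zero in $\T$. This
  contradicts~(\ref{small}), so the case does not occur.\smallskip

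  In the other two cases $b=a+1$. Then $u^1,v^0\in V_{a+1}$ are
  independent modulo $S$, so that $S_{a+1}=0$ and
  \begin{equation}\label{middle}
    \dim X^{10}_{a+1}=2,\qquad \dim X^{01}_{a+1}=0 .
  \end{equation}
  Note also that $\dim X^{00}_P=\dim X^{11}_P$, and that
  $\dim X^{10}_P$ and $\dim X^{01}_P$ differ by two.\smallskip

  {\em Case 2: $b=a+1$ and $a\in P$.} Here $a+2$ immediately precedes
  $a$. In the sum $\Theta_P^{\lambda\mu}$, the terms with
  $j\preceq a+2$ do not depend on $\lambda$, and the terms with
  $j\succeq a$ change sign when $\mu$ is changed. Hence
  $\Theta_P^{00}+\Theta_P^{01}=\Theta_P^{10}+\Theta_P^{11}$.
  By~(\ref{middle}) we also have $\Theta_Q^{01}=\Theta_Q^{10}$. Now
  (\ref{split}) and (\ref{inner}) give
  $$
  \Delta=\Theta_P^{01}-\Theta_P^{10}=\Theta^{01}-\Theta^{10}
  =2\eta+\epsilon_2 ,
  $$
  which lies in $[\eta,4J\eta]$.\smallskip

  {\em Case 3: $b=a+1$ and $a\in Q$.} Here $a$ immediately precedes
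  $a+2$. In the sum $\Theta_Q^{\lambda\mu}$, the terms with
  $j\preceq a$ do not depend on $\mu$, and the terms with
  $j\succeq a+2$ change sign when $\lambda$ is changed. Hence
  $\Theta_Q^{00}+\Theta_Q^{10}=\Theta_Q^{01}+\Theta_Q^{11}$.
  By~(\ref{middle}) we have $\Theta_P^{01}=\Theta_P^{10}$. Therefore
  $$
  \Theta_Q^{11}-\Theta_Q^{00}=\Theta_Q^{10}-\Theta_Q^{01}
  =\pm(\Theta^{01}-\Theta^{10}),
  $$
  and (\ref{split}) yields
  $$
  \Delta=(\Theta^{11}-\Theta^{00})\pm(\Theta^{01}-\Theta^{10})
  =(4a+4\pm2)\eta+\epsilon_1\pm\epsilon_2 .
  $$
  Since $0\leq a\leq J-2$, this lies in $[\eta,4J\eta]$ for either
  sign.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{three}]
  We check the hypotheses of Lemma~\ref{glue} for $\alpha(t)$. The
  form $\alpha(0)$ is $w\mapsto\alpha(w_0)$. Let $\Omega$ be the real
  volume form of $V_0\oplus\dots\oplus V_{q-1}$. If $p$ is even, then
  $\kappa=0$, and $\alpha(0)$ is a nonzero multiple of $\Omega$ by
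  Lemma~\ref{form}. If $p$ is odd, then $\kappa=1$ and
  $\alpha(0)=\Omega\wedge\ell$ with an $\R$-linear map
  $\ell:V_q\to\C$. This map is injective by Lemma~\ref{form}, so its
  real and imaginary parts are coordinates on $V_q$. This proves~(a).

  We claim that (b) holds with
  $$
  f_\rho(t)=\prod_{l=1}^{\nu}\,(1+\rho^{2l}t^2)
  $$
  for all sufficiently small $\rho>0$. Suppose not. Then along a
  sequence $\rho\to0$ there are Pl\"ucker vectors $w(\rho)$ with
  $F_{w(\rho)}\in\C f_\rho$. For $k=1,\dots,\nu$ let $w^k(\rho)$ be
  the vector $D(\rho^{-k})w(\rho)$, scaled to length one. After
  passing to a subsequence, $w^k(\rho)$ converges to a Pl\"ucker
  vector $w^k$ of a plane $W^k$.

  The polynomial $F_{w^k(\rho)}$ is a multiple of
  $f_\rho(\rho^{-k}t)$. The line spanned by the latter converges to
  the line spanned by $t^{2k-2}(1+t^2)$. Since $F_{w^k}\neq0$
  by~(\ref{order}), we conclude that $F_{w^k}$ is a nonzero multiple
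  of $t^{2k-2}(1+t^2)$. In particular $(W^k)^-$ and $(W^k)^+$ have
  levels $2k-2$ and $2k$.

  Let $k<\nu$. The components of level $2k$ of $w^k(\rho)$ and of
  $w^{k+1}(\rho)$ are proportional, since both are multiples of
  $w(\rho)_{2k}$. Their limits are nonzero, and are Pl\"ucker vectors
  of $(W^k)^+$ and $(W^{k+1})^-$. Hence $(W^k)^+=(W^{k+1})^-$. We
  obtain a chain of graded planes $Y^0,\dots,Y^\nu$, of levels
  $0,2,\dots,2\nu$, with
  $$
  Y^{k-1}=(W^k)^-,\qquad Y^k=(W^k)^+ .
  $$

  By Lemma~\ref{ends} we have $Y^0_P\neq Y^\nu_P$. So
  $Y^{k-1}_P\neq Y^k_P$ for at least one $k$. By Lemma~\ref{step},
  each such $k$ adds a number from $[\eta,4J\eta]$ to $\Theta_P$. The
  other values of $k$ leave $\Theta_P$ unchanged. Thus
  $\Theta_P(Y^\nu)-\Theta_P(Y^0)$ is represented by a real number
  between $\eta$ and $4J\nu\eta\leq1/2$, and it is not zero in $\T$.
  On the other hand Lemma~\ref{ends} shows that
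  $\Theta_P(Y^0)=\Theta_P(Y^\nu)=0$. This contradiction proves the
  claim, and Lemma~\ref{glue} completes the proof.
\end{proof}

\subsection*{The case $p=2$}

Let $\cP_N$ be the space of real polynomials of degree less than $N$,
where $N\geq2$. Call a linear operator $T$ on $\cP_N$ {\em lowering}
if $\deg Tf<\deg f$ for all $f\neq0$, and put
$$
\omega_T(f\wedge g)=f\cdot Tg-g\cdot Tf .
$$
For each value of the variable $s$ this is a decomposable form on
$\cP_N$. Its degree in $s$ is at most $2N-4$, because a plane in
$\cP_N$ has a basis of two polynomials of different degrees.

Let $\Gamma_N\subset\bigwedge^2\cP_N$ be the set of finite sums
\begin{equation}\label{gamma}
  \xi=\sum_l u_lf\wedge u_lg ,
\end{equation}
where $f,g$ are linearly independent real polynomials, the real
polynomials $u_l$ are not all zero, and all products lie in $\cP_N$.
It contains all Pl\"ucker vectors. It consists of the positive
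multiples of the elements of a compact set. Indeed, if
$h=\max(\deg f,\deg g)$, then up to a positive factor we may take
$f,g$ orthonormal in $\cP_{h+1}$, and we may take the positive
semidefinite tensor $\sum u_l\otimes u_l$ over $\cP_{N-h}$ to have
trace one. The element $\xi$ depends continuously on these data.

A lowering operator $T$ is {\em definite} if the polynomial
$\omega_T(\xi)$ is nonzero for every $\xi\in\Gamma_N$. For example
$d/ds$ is definite, since it gives $(fg'-gf')\sum u_l^2$.

\begin{lem}\label{double}
  Let $T$ be a definite operator on $\cP_M$, and let $N=2M$ or
  $N=2M-1$. Then there is a definite operator $T'$ on $\cP_N$ with the
  following property: if the coefficient of $s^k$ in $\omega_T$
  vanishes identically, then so does the coefficient of $s^{2k+1}$ in
  $\omega_{T'}$.
\end{lem}

\begin{proof}
  Write each polynomial as $f(s)=f_0(s^2)+sf_1(s^2)$. If $f\in\cP_N$,
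  then $f_0,f_1\in\cP_M$. Put
  $$
  \omega_0(f\wedge g)=f_0g_1-f_1g_0,\qquad
  \omega_1(f\wedge g)=\omega_T(f_0\wedge g_0)+\omega_T(f_1\wedge g_1).
  $$
  These two maps have no common zero on $\Gamma_N$. To see this, note
  that for $\xi$ as in~(\ref{gamma}),
  $$
  2s\,\omega_0(\xi)(s^2)
  =\bigl(f(-s)g(s)-f(s)g(-s)\bigr)\sum_l u_l(s)u_l(-s).
  $$
  The last sum equals $\sum|u_l(s)|^2$ on the imaginary axis, so it is
  not the zero polynomial. If $\omega_0(\xi)=0$, then $f/g$ is
  therefore even. Thus $f=v(s)\tilde f(s^2)$ and $g=v(s)\tilde g(s^2)$
  with polynomials $v,\tilde f,\tilde g$, the last two linearly
  independent. As $T$ is definite,
  $$
  \omega_1(\xi)=\omega_T\Bigl(\sum_l\sum_{c=0}^1
  (u_lv)_c\,\tilde f\wedge(u_lv)_c\,\tilde g\Bigr)\neq0 .
  $$

  For $\varepsilon>0$ define operators on $\cP_N$ by
  $$
  U_0f=f_0(s^2)-\varepsilon s\,(Tf_1)(s^2),\qquad
  U_1f=f_1(s^2)+\varepsilon s\,(Tf_0)(s^2),
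  $$
  and put $U=U_0+sU_1$. One checks on monomials that $U_1$ is lowering
  and that $U$ does not raise degrees. Also $U$ tends to the identity
  as $\varepsilon\to0$. So for small $\varepsilon$ the operator
  $T'=U_1U^{-1}$ is defined and lowering. We have
  \begin{align*}
    \omega_{T'}(Uf\wedge Ug)&=U_0f\cdot U_1g-U_0g\cdot U_1f\\
    &=\omega_0(f\wedge g)(s^2)+\varepsilon s\,\omega_1(f\wedge g)(s^2)\\
    &\qquad+\varepsilon^2s^2\,(Tf_0\cdot Tg_1-Tf_1\cdot Tg_0)(s^2).
  \end{align*}
  This proves the statement about coefficients. It also shows that, as
  $\varepsilon\to0$, the even part of $\omega_{T'}$ tends to
  $\omega_0(s^2)$, and the odd part divided by $\varepsilon$ tends to
  $s\,\omega_1(s^2)$. By compactness, $T'$ is definite for small
  $\varepsilon$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{two}]
  We claim that if $N-1$ is not a power of two, then there are a
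  definite operator $T$ on $\cP_N$ and an integer $0\leq k\leq2N-4$
  such that the coefficient of $s^k$ in $\omega_T$ vanishes
  identically.

  If $N=2M$, then $M\geq2$, and we apply Lemma~\ref{double} to $d/ds$
  on $\cP_M$. There the coefficient of $s^{2M-3}$ vanishes for reasons
  of degree, so we can take $k=2N-5$. If $N=2M-1$, then $M-1$ is not a
  power of two. By induction the claim holds for $M$ with some
  exponent $k'\leq2M-4$. Lemma~\ref{double} gives it for $N$ with
  $k=2k'+1\leq2N-5$.

  Now let $N=m+2$, so that $2N-4=2m$, and apply Lemma~\ref{real} with
  $V=\cP_N$, $\beta=\omega_T$ and $\varphi=s^k$.
\end{proof}

\subsection*{Consequences}

Replacing $A$ by $A-cI$ and $\varphi(s)$ by $\varphi(s+c)$, for large
$c$, moves all prescribed poles into the left half plane. So the open
set in Theorem~\ref{main} can be chosen to involve stable polynomials
only. The theorem does not decide whether a generic system with $n=mp$
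admits {\em some} stable closed loop polynomial. That is the question
of generic stabilizability, studied by Byrnes and
Anderson~\cite{ba84}.

We end by returning to the multiplicative inverse eigenvalue problem.
For $n\geq\max(m,p)$ let $E$ consist of the first $m$ columns, and $F$
of the first $p$ rows, of the $n\times n$ identity matrix. Put
$$
\cZ_{m,p}=\{I+EKF : K\in\R^{m\times p}\}.
$$
This is an affine space of dimension $mp$ on which the determinant is
not constant. By~\cite{rw01}, the corresponding complex problem is
generically solvable exactly when $n\leq mp$. The real problem has the
following answer.

\begin{co}
  If one of the conditions {\rm (i)--(iii)} of Theorem~\ref{main}
  holds, then for a generic real matrix $M$ every real monic
  polynomial of degree $n$ is the characteristic polynomial of some
  $MZ$ with $Z\in\cZ_{m,p}$. Otherwise there is a nonempty Euclidean
  open set of pairs $(M,\varphi)$ for which no such $Z$ exists.
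\end{co}

\begin{proof}
  This is Problem~\ref{problem} for the triple $(M,ME,F)$. Changes of
  basis in $\R^n$, $\R^m$ and $\R^p$ do not affect the set of
  polynomials which a triple admits. For a generic triple $(A,B,C)$
  the matrix $A$ is invertible, and $A^{-1}B$, $C$ and $CA^{-1}B$ have
  full rank. In suitable bases we then have $A^{-1}B=E$ and $C=F$, so
  the triple has the form $(M,ME,F)$.

  Theorem~\ref{main} provides a nonempty Zariski open set of triples
  in the first case, and a nonempty Euclidean open set of data in the
  second. Take the union of its images under all changes of basis.
  Its preimage under $M\mapsto(M,ME,F)$, respectively under
  $(M,\varphi)\mapsto(M,ME,F,\varphi)$, is open in the same topology,
  and it is nonempty by the preceding paragraph.
\end{proof}

\end{document}
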